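\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}

\title[Eigenvalue Clustering with Singular Disorder]{Eigenvalue Clustering and the Density of States of the Anderson Model with Singular Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
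We study how tightly the eigenvalues of the Anderson model on $\ZZ^d$, $d\ge2$, can cluster when the single-site law has no regularity. For every bounded, non-constant i.i.d.\ potential, including the Bernoulli potential, we prove that the density of states of any interval of length $\varepsilon\le 1/2$ is $O((\log 1/\varepsilon)^{-d})$. This holds at all energies and all disorder strengths. In this generality the best exponent previously available was $1$, due to Craig and Simon [\emph{Comm. Math. Phys.}, 90:207--218, 1983]. We also show that, with high probability, all eigenvalues of the model on a cube of side $L$ have multiplicity $O(\log L)$. The proofs adapt a method for bounding gaps in the spectra of discrete random matrices, and they do not use localization.
\end{abstract}

\maketitle

\section{Introduction}

The regularity of the integrated density of states $N$ is a basic question in the theory of random Schr\"odinger operators. If the potential is i.i.d.\ with a bounded density, then $N$ is Lipschitz by the estimate of Wegner \cite{Wegner}. His argument transfers regularity from the single-site law to the spectrum, so it yields no modulus of continuity when that law has atoms. In dimension one, transfer matrices show that $N$ is nevertheless H\"older continuous for every bounded non-constant law; see Le Page \cite{LePage} and Carmona, Klein and Martinelli \cite{CKM}.

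Much less is known on $\ZZ^d$ for $d\ge2$. Craig and Simon \cite{CS} proved that
\begin{equation}\label{eq:CS}
N(E+\varepsilon)-N(E)\le \frac{C}{\log(1/\varepsilon)}
\end{equation}
for every bounded ergodic potential. Delyon and Souillard \cite{DelS} gave a short proof of continuity, and Bourgain and Klein \cite{BKl} obtained a deterministic form of \eqref{eq:CS}. None of these arguments uses independence. To our knowledge, it has remained open whether independence alone, for instance for a Bernoulli potential, improves the power of the logarithm in \eqref{eq:CS} throughout the spectrum.

Progress on singular disorder has come from the study of localization. Following the work of Bourgain and Kenig \cite{BKe} in the continuum, localization near the spectral edge for the lattice Bernoulli model was proved by Ding and Smart \cite{DS} for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and recently by Li, Liu and Zhang \cite{LLZ} for all $d\ge2$. Li \cite{Li} treated large disorder for $d=2$. The Wegner-type estimates in this line of work are proved inside a multiscale induction, and they apply only at the energies where that induction establishes localization.

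A related question concerns multiplicities in finite volume. An eigenvector on a cube of side $L$ is determined by its values on one face, so all multiplicities are $O(L^{d-1})$. This order is attained when $d=2$ and the potential is constant. Lindblad and Guerrero \cite{LG} asked when the finite-volume model has simple eigenvalues and non-vanishing eigenvectors, and showed that for Bernoulli potentials these conditions fail with positive probability.

Such questions are better understood for dense random matrices with discrete entries. Nguyen, Tao and Vu \cite{NTV} bounded the gaps between eigenvalues of Wigner matrices, and Christoffersen, Luh, O'Rourke and Shearer \cite{CLOS} did so for singular values of sample covariance matrices. Their method turns a cluster in the spectrum into a small ball event for one column. It then rules out compressible vectors and averages over the choice of column.

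In this paper, we carry that method over to the lattice and raise the exponent in \eqref{eq:CS} from $1$ to $d$. We also reduce the bound on multiplicities from $O(L^{d-1})$ to $O(\log L)$. The main obstacle is that a column of our matrix contains only one random entry.

\subsection{Notation}

For $x\in\ZZ^d$ we write $|x|=\max_i|x_i|$, and $e_1,\dots,e_d$ is the standard basis. We set $Q_r(z)=\{x\in\ZZ^d:|x-z|\le r\}$ and $Q_r=Q_r(0)$. The cardinality of a set $S$ is $|S|$. Functions are real-valued, $\|\cdot\|$ is the Euclidean norm, and a function on a subset of $\ZZ^d$ is extended by zero. The L\'evy concentration function of a real random variable is
\[
\cL(\xi,t)=\sup_{a\in\RR}\PP(|\xi-a|\le t).
\]

Positive constants $C,c$ may change from line to line. They depend only on $d,K,\kappa,q$ from Assumption \ref{ass} and on the parameters fixed at the start of the statement at hand. The same is true of the threshold implicit in ``for large $r$'', where $r$ is an integer. Every event we estimate is a semialgebraic condition on finitely many values of the potential, and so is measurable.

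\subsection{The model and assumptions}

We consider the operator
\[
(H\phi)(x)=\sum_{i=1}^d\big(\phi(x+e_i)+\phi(x-e_i)\big)+V(x)\phi(x),\qquad x\in\ZZ^d.
\]
Multiplication by $(-1)^{x_1+\dots+x_d}$ conjugates $H+2d$ to $-\Delta+V$. For a cube $\Lambda$, the restriction of $H$ to $\ell^2(\Lambda)$ is denoted by $H_\Lambda$.

\begin{assumption}\label{ass}
The dimension satisfies $d\ge2$. The variables $V(x)$ are independent, and there are constants $K\ge1$ and $\kappa,q\in(0,1)$ such that
\[
|V(x)|\le K\qquad\text{and}\qquad \cL(V(x),\kappa)\le q\qquad\text{for all }x\in\ZZ^d.
\]
\end{assumption}

Every bounded, non-constant i.i.d.\ potential satisfies these conditions. Indeed, if we fix two points of its support, then any short enough interval misses a fixed neighborhood of one of them.

In the i.i.d.\ case, the expected empirical spectral measure of $H_{Q_L}$ converges weakly as $L\to\infty$ to a probability measure $\nu$; see \cite[Chapter 3]{AW}. The integrated density of states is $N(E)=\nu((-\infty,E])$.

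\subsection{Main results}

\begin{theorem}[Main result]\label{thm:main}
Let $V$ be i.i.d.\ and satisfy Assumption \ref{ass}. There is a constant $C$ such that, for all $E\in\RR$ and $0<\varepsilon\le1/2$,
\[
N(E+\varepsilon)-N(E)\le \frac{C}{(\log(1/\varepsilon))^{d}} .
\]
\end{theorem}

We make three comments on this theorem. First, there is no restriction on the energy or on the strength of the disorder. The theorem therefore covers weak disorder in $d\ge3$, where extended states are expected.

Second, the exponent has a simple meaning. A cube of side $L=\log(1/\varepsilon)$ carries about $L^d\nu(I)$ states with energy in an interval $I$ of length $\varepsilon$. The bound \eqref{eq:CS} allows this number to be of order $L^{d-1}$, while Theorem \ref{thm:main} says that it is bounded.

Third, the number of such states has an exponential tail, up to a small error. This statement does not need identical distributions.

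\begin{theorem}\label{thm:box}
Under Assumption \ref{ass}, there are $C,c>0$ such that, for all $E\in\RR$ and all integers $L,k\ge1$,
\[
\PP\big(H_{Q_L}\text{ has at least $k$ eigenvalues within $e^{-CL}$ of }E\big)\le Ce^{-ck}+Ce^{-cL^{1/6}}.
\]
Here eigenvalues are counted with multiplicity.
\end{theorem}

For exact degeneracies we can treat all energies at once.

\begin{theorem}\label{thm:mult}
Under Assumption \ref{ass}, there are $C,c>0$ such that, for all integers $L,k\ge1$,
\[
\PP\big(H_{Q_L}\text{ has an eigenvalue of multiplicity at least }k\big)\le CL^de^{-ck}+Ce^{-cL^{1/6}}.
\]
In particular, all multiplicities are $O(\log L)$ with probability $1-o(1)$.
\end{theorem}

\begin{remark}
We do not prove that $N$ is H\"older continuous, or that $H_{Q_L}$ has simple spectrum. Nor do we obtain the Wegner estimate anticipated in the introduction of \cite{DS}, since Theorem \ref{thm:box} gives no information when $k=1$.
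\end{remark}

\subsection{Proof Strategy}

To explain the ideas, suppose that $V(x)$ is uniform on $\{0,1\}$. We describe why a fixed $E$ is unlikely to be an eigenvalue of $H_\Lambda$ of large multiplicity.

In \cite{CLOS}, a small gap forces the product of two quantities to be small. One is a coordinate of a singular vector, and the other is a linear form in the corresponding column. The lattice analogue is as follows. If $H_\Lambda\phi=E\phi$ and $\phi(x)\ne0$, then $V(x)$ is determined by $E$ and the rest of the potential. This has probability at most $1/2$. In a large eigenspace we can pass to the vectors that vanish at $x$ and repeat the argument at another site. For $m$ sites chosen in advance, we gain a factor $2^{-m}$.

We do not know in advance where the eigenvectors are nonzero. As in \cite{NTV,CLOS}, we average over the choice of sites. If the vectors are nonzero on a fraction $\rho$ of the candidates, this costs $\rho^{-m}$. For dense matrices any constant $\rho$ is enough, and it is supplied by incompressibility in the sense of Rudelson and Vershynin \cite{RV}. Here we need $\rho>1/2$. We prove that every eigenvector is nonzero on a fraction $1-\varepsilon$ of one of a bounded number of deterministic sets.

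This takes two steps. The first shows that solutions are incompressible, meaning that they occupy a positive fraction of a cube. The second shows that the occupied set is almost invariant under translations of small macroscopic length. Both rest on one estimate. When the equation is solved layer by layer, the value at the end of a diagonal segment is an affine function of the potential on that segment. As in the treatment of simultaneous small ball events in \cite{CLOS}, we give each constraint its own set of independent entries, which here is a segment.

The first step is a probabilistic unique continuation principle, and we claim no novelty for the principle itself. The use of diagonals goes back to Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS} and, for random potentials, to \cite{DS}. A version with positive density for $d=2$ appears in \cite{Li}. A version in all dimensions, proved by a bootstrap and by revealing the potential adaptively, is the main ingredient of \cite{LLZ}. Our argument is of the same kind, and we give it in full in the form that we need. The new points are the passage to density $1-\varepsilon$ and its use to count eigenvalues without a multiscale analysis.

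\subsection{Applications}

In the i.i.d.\ case, consider the logarithmic potential
\[
\gamma(E)=\int\log|E-s|\,d\nu(s).
\]
For $d=1$ this is the Lyapunov exponent, by the Thouless formula. The proof of \eqref{eq:CS} in \cite{CS} rests on a lower bound for $\gamma$. The modulus in \eqref{eq:CS} just fails the Dini condition that would give continuity of $\gamma$, whereas the modulus in Theorem \ref{thm:main} satisfies it.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, the function $\gamma$ is continuous on $\RR$, and $|\gamma(E+\varepsilon)-\gamma(E)|\le C(\log(1/\varepsilon))^{1-d}$ for $0<\varepsilon\le 1/100$.
\end{corollary}

\begin{proof}
The function $\gamma_\eta(E)=\int\log\max\{|E-s|,\eta\}\,d\nu(s)$ is $\eta^{-1}$-Lipschitz. For $\eta\le1/10$, Theorem \ref{thm:main} gives
\[
0\le\gamma_\eta(E)-\gamma(E)=\int_0^\eta \nu((E-t,E+t))\,\frac{dt}{t}\le C(\log(1/\eta))^{1-d}.
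\]
Take $\eta=\sqrt\varepsilon$.
\end{proof}

A second application concerns the linear system $\dot u=H_{Q_L}u+Gf$, with input matrix $G$ and control $f$. By the Hautus criterion \cite{Hautus}, the least number of columns of a matrix $G$ that makes the system controllable is the largest multiplicity of an eigenvalue. By Theorem \ref{thm:mult}, this number is $O(\log L)$ with high probability. Without disorder, a square needs $2L+1$ inputs.

\subsection{Outline}

Section \ref{sec:tools} collects the anti-concentration estimates. Section \ref{sec:comp} rules out compressible solutions, and Section \ref{sec:incomp} shows that the remaining solutions nearly fill a block. The three theorems are proved in Section \ref{sec:proofs}.

\section{Anti-concentration tools}\label{sec:tools}

We use the Kolmogorov--Rogozin inequality \cite{Rogozin} in the following form. The bound by $q$ comes from conditioning on all summands but one.

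\begin{lemma}\label{lem:KR}
There is an absolute constant $C_0$ with the following property. If $\xi_1,\dots,\xi_n$ are independent, $t>0$, and at least $k\ge1$ of them satisfy $\cL(\xi_i,t)\le q$, then
\[
\cL(\xi_1+\dots+\xi_n,t)\le q_k:=\min\Big\{q,\frac{C_0}{\sqrt{k(1-q)}}\Big\}.
\]
\end{lemma}

The next lemma replaces tensorization when the trials are chosen adaptively.

\begin{lemma}\label{lem:trials}
Let $(\cF_i)_{0\le i\le n}$ be a filtration and let $0<p<1$. Let $\mathcal A_i\in\cF_{i-1}$ and $\mathcal S_i\in\cF_i$ be events such that $\mathcal S_i\subset\mathcal A_i$, and $\PP(\mathcal S_i\mid\cF_{i-1})\ge1-p$ on $\mathcal A_i$. The probability that at least $m$ of the $\mathcal A_i$ and at most $s$ of the $\mathcal S_i$ occur is at most $p^{-s}(p(2-p))^m$.
\end{lemma}

\begin{proof}
On $\mathcal A_i$ we have $\EE[p^{\mathbf 1_{\mathcal S_i}}\mid\cF_{i-1}]\le1-(1-p)^2=p(2-p)$. Hence
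\[
\prod_{j\le i}p^{\mathbf 1_{\mathcal S_j}}\,(p(2-p))^{-\mathbf 1_{\mathcal A_j}}
\]
is a supermartingale. Apply Markov's inequality at $i=n$.
\end{proof}

We now turn a family of approximate eigenvectors into a small ball event.

\begin{lemma}\label{lem:tri}
Let $\Lambda$ be a cube and let $z_1,\dots,z_m\in\Lambda$ be deterministic.
\begin{enumerate}
\item[(a)] Fix $E\in\RR$ and $\eta,\tau>0$ with $2\eta\le\kappa\tau^2$. With probability at most $q^m$, there are $\phi_1,\dots,\phi_m\in\ell^2(\Lambda)$ of norm one such that, for every $j$,
\[
\|(H_\Lambda-E)\phi_j\|\le\eta,\qquad |\phi_j(z_j)|\ge\tau,\qquad \phi_j(z_i)=0\ \text{ for }i<j.
\]
\item[(b)] With probability at most $|\Lambda|q^m$, some eigenspace of $H_\Lambda$ contains nonzero vectors $\phi_1,\dots,\phi_{m+1}$ with $\phi_j(z_j)\ne0$ for $j\le m$ and $\phi_j(z_i)=0$ for $i<j\le m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
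Both events are empty unless the $z_i$ are distinct. Condition on the potential away from these sites.

For (a), let $\Omega\subset\RR^m$ be the set of values of $(V(z_i))_{i\le m}$ for which the event holds. Suppose that $a,a'\in\Omega$ agree in all coordinates $i>j$. Denote the corresponding matrices by $H_\Lambda,H'_\Lambda$ and the corresponding $j$-th vectors by $\phi_j,\phi_j'$. Since the matrices are symmetric,
\begin{equation}\label{eq:green}
\begin{split}
\langle (H_\Lambda-E)\phi_j,\phi_j'\rangle-\langle\phi_j,(H'_\Lambda-E)\phi_j'\rangle
&=\sum_{i=1}^m(a_i-a_i')\phi_j(z_i)\phi_j'(z_i)\\
&=(a_j-a_j')\phi_j(z_j)\phi_j'(z_j).
\end{split}
\end{equation}
Thus $|a_j-a_j'|\le2\eta/\tau^2\le\kappa$. Reveal $V(z_m),V(z_{m-1}),\dots,V(z_1)$ in this order. For the outcome to lie in $\Omega$, each variable must fall in an interval of radius $\kappa$ determined by those revealed before it. This has probability at most $q^m$.

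For (b), the vector $\phi_{m+1}$ shows that the common eigenvalue $E$ is also an eigenvalue of the minor obtained by deleting the rows and columns $z_1,\dots,z_m$. The conditioning has fixed this minor, so there are at most $|\Lambda|$ candidates for $E$. For each of them the left side of \eqref{eq:green} is zero, and the preceding argument gives the bound $q^m$.
\end{proof}

\section{Compressible solutions}\label{sec:comp}

The goal of this section is Theorem \ref{thm:uc}, which says that a solution cannot be extremely close to a sparse function. The spectrum lies in $[-K-2d,K+2d]$. From now on we therefore fix an energy with $|E|\le K+2d+1$, and we put $D=2K+4d+1$.

\begin{definition}
A function $\phi:\ZZ^d\to\RR$ is an \emph{$\eta$-solution} on a set $Q$ if $|\phi|\le1$ and $|(H-E)\phi|\le\eta$ at every site of $Q$.
\end{definition}

For Theorem \ref{thm:mult} we also need the \emph{exact version} of each statement about $\eta$-solutions. It is obtained by the following replacements.
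\begin{itemize}
\item An $\eta$-solution on $Q$ becomes any function satisfying $H\phi=E\phi$ on $Q$ for some real $E$, which may depend on $V$ and $\phi$.
\item A lower bound on $|\phi(x)|$ becomes $\phi(x)\neq0$.
\item A bound $|\phi(x)|\le\eta$ becomes $\phi(x)=0$.
\end{itemize}
Only Proposition \ref{prop:exposure} needs a separate proof in the exact case.

We begin with the cone property, taken from \cite[Section 2]{LZ}.

\begin{lemma}\label{lem:cone}
Let $e=\pm e_i$, and suppose that $|(H-E)\phi(x+e)|\le|\phi(x)|/2$. Then $|\phi|\ge|\phi(x)|/(2D)$ at one of the sites $x+e$, $x+2e$, $x+e\pm e_j$ with $j\ne i$. If instead $\phi(x)\neq0$ and the eigenvalue equation holds at $x+e$ for some real energy, then $\phi\ne0$ at one of these sites.
\end{lemma}

\begin{proof}
Solve the expression for $(H-E)\phi(x+e)$ for $\phi(x)$. The absolute values of the coefficients at the listed sites add up to at most $2K+4d$ in the first case.
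\end{proof}

Next we solve the equation layer by layer. Let $a\in\ZZ$, let $T$ be a finite subset of the two layers $\{x_1\in\{a-1,a\}\}$, and let $f\in\RR^T$. Define $u_f$ to equal $f$ on $T$ and zero on the rest of these layers. For $x_1\ge a$, set
\begin{equation}\label{eq:rec}
u_f(x+e_1)=(E-V(x))u_f(x)-u_f(x-e_1)-\sum_{i=2}^d\big(u_f(x+e_i)+u_f(x-e_i)\big).
\end{equation}
Then $u_f(x)=\langle w_x,f\rangle$ for a random vector $w_x\in\RR^T$. By induction on $x_1\geq a$, we have $\|w_x\|\le D^{x_1-a}$, and the entries of $w_x$ are polynomials in $E$ of degree at most $x_1-a$. The same induction shows that $w_y$ can depend on $V(x)$ only if
\begin{equation}\label{eq:dep}
y_1-x_1-1\ge\sum_{i=2}^d|y_i-x_i|.
\end{equation}

\begin{definition}
Put $v_1=e_1-e_2$ and $v_j=e_1+e_j$ for $2\le j\le d$. For $v\in\{v_1,\dots,v_d\}$, the \emph{segment} with direction $v$, length $b\ge1$ and \emph{tip} $y$ is the set
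\[
\{y-e_1-tv:\ t=0,1,\dots,b-1\}.
\]
\end{definition}

The vectors $v_1,\dots,v_d$ form a basis of the lattice of points with even coordinate sum. Note that the tip does not belong to the segment.

\begin{lemma}\label{lem:order}
Any finite family of disjoint segments in $\{x_1\ge a\}$ with a common direction has a deterministic ordering $\ell_1,\dots,\ell_n$ with the following property. Let $y_i$ be the tip of $\ell_i$, and let $\cF_i$ be generated by the potential outside $\ell_{i+1}\cup\dots\cup\ell_n$. Then
\begin{equation}\label{eq:tip}
w_{y_i}=R_i+\sum_{x\in\ell_i}\pm V(x)\,w_x,
\end{equation}
where the signs are deterministic, and $R_i$ and the $w_x$ with $x\in\ell_i$ are $\cF_{i-1}$-measurable.
\end{lemma}

\begin{proof}
Write the direction as $v=e_1+\sigma e_j$ with $\sigma=\pm1$. Call $h(x)=x_1-\sigma x_j$ the level of $x$; it is constant on each segment. By \eqref{eq:dep}, $w_y$ depends only on the potential at levels at most $h(y)-1$. At level $h(y)-1$ it depends only on the sites $y-e_1-tv$ with $t\ge0$. Order the segments by increasing level, and within a level by increasing first coordinate of the tip.

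Let $h_i$ be the level of $\ell_i$ and let $b$ be its length. Then $w_y$ is $\cF_{i-1}$-measurable whenever $h(y)\le h_i$, and so is $w_{y_i-bv}$. A site $x\in\ell_i$ has exactly two neighbors of level $h_i+1$, namely $x+e_1$ and $x-\sigma e_j=x+e_1-v$. Hence \eqref{eq:rec} shows that
\[
w_{x+e_1}+w_{x+e_1-v}+V(x)w_x
\]
is $\cF_{i-1}$-measurable. Multiply this by $(-1)^t$ at $x=y_i-e_1-tv$, and sum over $0\le t<b$. The first two terms telescope to $w_{y_i}\pm w_{y_i-bv}$, which gives \eqref{eq:tip}.
\end{proof}

The following estimate is used both here and in Section \ref{sec:incomp}.

\begin{proposition}\label{prop:exposure}
There are constants $C_1,C$ such that the following holds for large $r$. Let $a\in[-2r,-r]$ be an integer, put $\Pi=\{x\in Q_{10r}:x_1\in\{a-1,a\}\}$, and let $T\subset\Pi$ satisfy $|T|\le s$. Fix disjoint segments $\ell_1,\dots,\ell_n$ with a common direction that lie, together with their tips, in $\{x\in Q_{5r}:a\le x_1\le2r\}$. Let $k\ge1$, $m\ge0$, $0<\tau\le1$ and
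\begin{equation}\label{eq:eta}
\eta=\tau^2e^{-C_1r}.
\end{equation}
Consider the event that there is an $\eta$-solution $\phi$ on $Q_{10r}$ such that
\begin{enumerate}
\item[(i)] $|\phi|\le\eta$ on $\Pi\setminus T$ and at all the tips, and
\item[(ii)] at least $m$ of the segments each contain at least $k$ sites with $|\phi|\ge\tau$.
\end{enumerate}
This event has probability at most
\begin{equation}\label{eq:exposure}
r^{C}q_k^{-3s}\big(q_k(2-q_k)\big)^{m/2}.
\end{equation}
The exact version also holds.
\end{proposition}

\begin{proof}
We may take $s=|T|$ and order the segments as in Lemma \ref{lem:order}. Note that $s,n\le|Q_{10r}|$.

\emph{The approximate case.} Suppose that $\phi$ is as in the statement, and let $f=\phi|_T$. Computing $u_f$ at a site of a segment or at a tip takes at most $4r$ steps of \eqref{eq:rec} and involves only sites of $Q_{10r}$. So $|\phi-u_f|\le D^{4r}\eta$ at all such sites. Put $\beta=2D^{4r}\eta$, and choose $C_1$ so large that
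\begin{equation}\label{eq:beta}
\beta\le\frac{\kappa^2\tau^2}{4(s+n)}\qquad\text{and}\qquad 1+nD^{8r}\beta^{-2}\le\beta^{-3}.
\end{equation}
Then $|u_f(y_i)|\le\beta$ for all $i$, and $|u_f|\ge\tau/2$ at the sites in (ii).

We measure the information in the first $i$ constraints by the determinant of the $\cF_i$-measurable matrix
\[
M_i=I+\beta^{-2}\sum_{j\le i}w_{y_j}w_{y_j}^{\mathrm T}.
\]
This is the elliptical potential argument of sequential regression; see, for example, \cite{APS}. Call $i$ \emph{active} if there is $g\in\RR^T$ such that $g^{\mathrm T}M_{i-1}g\le s+n$ and $|\langle w_x,g\rangle|\ge\tau/2$ for at least $k$ sites $x\in\ell_i$. This event belongs to $\cF_{i-1}$. Taking $g=f$ shows that, on the event in the statement, at least $m$ indices are active.

Call an active index \emph{successful} if $\det M_i\ge\beta^{-1}\det M_{i-1}$. The determinants are nondecreasing, $\det M_0=1$, and $\det M_n\le\beta^{-3s}$ by \eqref{eq:beta}. So at most $3s$ indices are successful.

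Now condition on $\cF_{i-1}$, suppose that $i$ is active, and fix a vector $g$ as in the definition. By \eqref{eq:tip} and Lemma \ref{lem:KR}, we have $|\langle w_{y_i},g\rangle|\ge\kappa\tau/2$ with conditional probability at least $1-q_k$. In that case the Cauchy--Schwarz inequality and \eqref{eq:beta} give
\[
\frac{\det M_i}{\det M_{i-1}}=1+\beta^{-2}w_{y_i}^{\mathrm T}M_{i-1}^{-1}w_{y_i}
\ge\beta^{-2}\,\frac{\langle w_{y_i},g\rangle^2}{g^{\mathrm T}M_{i-1}g}\ge\beta^{-1}.
\]
Lemma \ref{lem:trials} bounds our probability by $q_k^{-3s}(q_k(2-q_k))^m$, which is at most \eqref{eq:exposure}.

\emph{The exact case.} We now display the dependence on $E$. Let $W_i(E)$ be the span of $w_{y_1}(E),\dots,w_{y_i}(E)$. Call $i$ \emph{$E$-active} if $w_x(E)\notin W_{i-1}(E)$ for at least $k$ sites $x\in\ell_i$. If $\phi$ is as in the exact statement, with energy $E$, then $f=\phi|_T$ is orthogonal to $W_n(E)$. Hence at least $m$ indices are $E$-active.

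Fix $E$, condition on $\cF_{i-1}$, and suppose that $i$ is $E$-active. Choose a linear functional that vanishes on $W_{i-1}(E)$ and is nonzero at $k$ of the vectors $w_x(E)$, $x\in\ell_i$. Apply it to \eqref{eq:tip}. By Lemma \ref{lem:KR}, the dimension increases at step $i$ with conditional probability at least $1-q_k$. It can increase at most $s$ times. By Lemma \ref{lem:trials}, at least $m/2$ indices are $E$-active with probability at most
\[
p_*:=q_k^{-s}\big(q_k(2-q_k)\big)^{m/2}.
\]
This bound has two variants. By conditioning, it applies to the indices after $i$ when $E$ is $\cF_i$-measurable. It also applies when $E$ is replaced by an indeterminate $X$ and spans are taken over the field $\RR(X)$. In that case we use a real-linear functional on $\RR(X)^T$.

For each $i$, choose by a fixed rule a nonzero minor of maximal size of the matrix $(w_{y_1}(X),\dots,w_{y_i}(X))$, with the empty minor equal to $1$. It has at most $4rs$ real roots, and they are $\cF_i$-measurable. Outside an event of probability $(1+4rsn)p_*$, the following two statements hold:
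\begin{itemize}
\item fewer than $m/2$ indices are $X$-active;
\item for each $i$ and each such root $E$, fewer than $m/2$ indices after $i$ are $E$-active.
\end{itemize}

Assume these statements, and let $E$ be any real number. Substituting $E$ for $X$ cannot increase a rank. Let $i_0$ be the first index with $\dim W_{i_0}(E)<\dim W_{i_0}(X)$, and let $i_0=n$ if there is none. For $i\le i_0$ we have $\dim W_{i-1}(E)=\dim W_{i-1}(X)$, so every $E$-active index $i\le i_0$ is $X$-active. If $i_0<n$, then $E$ is a root of the minor chosen at step $i_0$. In all cases fewer than $m$ indices are $E$-active. This proves \eqref{eq:exposure}.
\end{proof}

We deduce that the density of a sparse solution grows from one scale to the next.

\begin{lemma}\label{lem:step}
There are constants $\delta_*,c\in(0,1)$ such that the following holds for large $r$. Let $\frac12r^{1-d}\le\delta\le\delta_*$ and $\delta'=\min\{\delta_*,\delta^{1-1/(2d)}\}$. Let $\tau,\eta$ be as in \eqref{eq:eta}. With probability at least $1-e^{-c\sqrt r}$, every $\eta$-solution $\phi$ on $Q_{10r}$ with
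\[
|\{x\in Q_r:|\phi(x)|\ge\tau\}|\ge\delta r^d
\]
satisfies $|\{x\in Q_{10r}:|\phi(x)|>\eta\}|\ge\delta'(10r)^d$. The exact version also holds.
\end{lemma}

\begin{proof}
Suppose that $\phi$ is a counterexample, and call the two sets $S$ and $S'$. Put
\[
s=\lceil2\cdot10^d\delta'r^{d-1}\rceil,\qquad m_0=\delta^{1-1/d}r^{d-1}.
\]
By averaging, there are integers $a\in[-2r,-r]$ and $b\in[r+1,2r]$ such that $S'$ has at most $s$ points with $x_1\in\{a-1,a\}$ and at most $s$ points with $x_1=b$. Let $T$ be the first of these two sets of points.

Let $n_j$ be the number of lines parallel to $v_j$ that meet $S$. The Loomis--Whitney inequality \cite{LW}, in the basis $v_1,\dots,v_d$, states that $|S|^{d-1}\le n_1\cdots n_d$. So $n_j\ge m_0$ for some $j$. On each line parallel to $v_j$ that meets $Q_r$, take the segment of lattice points with $-r\le x_1\le b-1$. There are at most $Cr^{d-1}$ such segments. Their tips are distinct points of the layer $x_1=b$, and the segments and tips lie in $Q_{5r}$. Discard the at most $s$ segments whose tips belong to $S'$. For the remaining family, the event of Proposition \ref{prop:exposure} occurs with $k=1$ and $m=m_0-s$.

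Since $s\ge\delta r^{d-1}$, there are at most $(C/\delta)^s$ choices for $T$, and as many for the discarded segments. A union bound over these sets and over $a,b,j$ bounds the probability of a counterexample by
\[
r^C\exp\big(Cs\log(C/\delta)-c(m_0-s)\big).
\]
We have $s\le C\delta^{1/(2d)}m_0+1$, $\log(1/\delta)\le C\log r$ and $m_0\ge\sqrt{r/2}$. If $\delta_*$ is small and $r$ is large, then $s\le m_0/2$ and the bound is at most $e^{-c\sqrt r}$. The same proof applies in the exact case.
\end{proof}

\begin{theorem}\label{thm:uc}
Let $c_0=20^{-d}\delta_*$. For every $A\ge1$ there is $C_2$ such that, for large $r$, the following holds with probability at least $1-e^{-r^{1/5}}$. Every $e^{-C_2r}$-solution $\phi$ on $Q_r$ with $|\phi(0)|\ge e^{-Ar}$ satisfies
\[
|\{x\in Q_r:|\phi(x)|\ge e^{-C_2r}\}|\ge c_0r^d .
\]
The exact version also holds.
\end{theorem}

\begin{proof}
Put $C'=C_1+20A+\log(4D)$ and $C_2=C'+A$. Let $r_j=10^j\lceil\sqrt r\rceil$, and let $J$ be the largest index with $r_J\le r/2$. Define
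\[
\delta_0=\tfrac12r_0^{1-d},\qquad \delta_{j+1}=\min\{\delta_*,\delta_j^{1-1/(2d)}\}.
\]
This sequence is nondecreasing and reaches $\delta_*$ after $O(\log\log r)$ steps. Hence $\delta_J=\delta_*$. For every $j<J$ and every center in $Q_{r/2}$, apply Lemma \ref{lem:step} at scale $r_j$ with $\delta=\delta_j$ and $\tau=e^{-(C'+20A)r_j}$. All of its conclusions hold with probability at least $1-e^{-r^{1/5}}$, and we work on this event.

Given $\phi$, let $z$ maximize $|\phi(x)|e^{-2A|x|}$ over $Q_r$. Comparison with $x=0$ gives $|z|\le r/2$ and $|\phi(z)|\ge e^{-Ar}$. On $Q_{r/2}(z)$, the function $\psi=\phi/\phi(z)$ satisfies
\[
|\psi(x)|\le e^{2A|x-z|},\qquad |(H-E)\psi(x)|\le e^{-C'r}.
\]
We claim that, for $0\le j\le J$,
\begin{equation}\label{eq:induct}
|\{x\in Q_{r_j}(z):|\psi(x)|\ge e^{-C'r_j}\}|\ge\delta_jr_j^d .
\end{equation}

For $j=0$, apply Lemma \ref{lem:cone} $\lfloor r_0/2\rfloor$ times in the direction $e_1$, starting from $z$. This gives at least $r_0/2$ distinct sites of $Q_{r_0}(z)$ at which $|\psi|\ge(2D)^{-r_0}$.

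Suppose that \eqref{eq:induct} holds for some $j<J$. With the above choice of $\tau$, the parameter in Lemma \ref{lem:step} is $\eta=e^{-(2C'+40A+C_1)r_j}$. Since $8C'\ge20A+C_1$,
\[
e^{20Ar_j}\eta\ge e^{-C'r_{j+1}}\ge e^{-C'r}.
\]
So $e^{-20Ar_j}\psi$ is an $\eta$-solution on $Q_{10r_j}(z)$, and Lemma \ref{lem:step} gives \eqref{eq:induct} for $j+1$.

The theorem follows from \eqref{eq:induct} with $j=J$, because $r_J\ge r/20$. In the exact case, take $z=0$ and run the same induction on the support of $\phi$.
\end{proof}

\section{Incompressible solutions and full blocks}\label{sec:incomp}

The density $c_0$ in Theorem \ref{thm:uc} is small, while Lemma \ref{lem:tri} is useful only at densities above $q$. In this section we close that gap. We first show that a solution is rarely small at the tip of a segment on which it is often large.

\begin{lemma}\label{lem:tips}
For every $\zeta\in(0,1)$ there are $\theta\in(0,\frac1{4d}]$ and $k\ge1$ such that the following holds for large $r$. Let $v\in\{v_1,\dots,v_d\}$ and $b=\lfloor\theta r\rfloor$, and let $\tau,\eta$ be as in \eqref{eq:eta}. Call $y\in Q_{3r/2}$ \emph{exceptional} for $\phi$ if $|\phi(y)|\le\eta$ and the segment with direction $v$, length $b$ and tip $y$ contains at least $k$ sites with $|\phi|\ge\tau$.

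With probability at least $1-e^{-r}$, every $\eta$-solution on $Q_{10r}$ has at most $\zeta r^d$ exceptional sites. The exact version also holds.
\end{lemma}

\begin{proof}
Divide the sites $y\in Q_{3r/2}$ into $b$ classes according to $y_1$ modulo $b$. The segments whose tips lie in one class are disjoint and contained in $Q_{2r}$. Put $m=\zeta r^d/b$. Each class has at most $Cm/\zeta$ members, where $C$ depends only on $d$.

If some solution has more than $\zeta r^d$ exceptional sites, then one class contains at least $m$ of them. We take a union bound over the class and over the set of its exceptional members. For each choice, apply Proposition \ref{prop:exposure} with $a=-2r$ and $T=\Pi$, so that
\[
s=2(20r+1)^{d-1}\le C\theta m/\zeta .
\]
Choose $\theta$ so small that $3s\le m/4$ and $m\ge2r$. The second condition can be met because $d\ge2$. The total probability is at most
\[
b\,2^{Cm/\zeta}\,r^C\,2^{m/2}q_k^{m/4}.
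\]
Since $q_k\to0$, we can choose $k$ so that this is at most $br^Ce^{-m}\le e^{-r}$. The same proof applies in the exact case.
\end{proof}

\begin{definition}
For integers $1\le g\le b$, a \emph{$(b,g)$-block} is a set of the form
\[
\Big\{p+de_1+\sum_{j=1}^dt_jv_j:\ t\in\{0,\dots,b-1\}^d\Big\},\qquad p\in\{0,e_1\}+\sum_{j=1}^d g\ZZ\, v_j .
\]
A function $\phi$ is \emph{$(\varepsilon,\tau)$-full} on a block $B$ if $|\phi|\ge\tau$ on at least $(1-\varepsilon)|B|$ sites of $B$.
\end{definition}

If $g\ge cr$, then the number of blocks contained in a cube of radius $Cr$ is bounded independently of $r$.

\begin{theorem}\label{thm:full}
Let $A\ge1$ and $\varepsilon\in(0,1)$. There are $C_3,c>0$ and, for large $r$, integers $cr\le g\le b\le r$ such that the following holds for each $z\in\ZZ^d$ with probability at least $1-2e^{-r^{1/5}}$. Every $e^{-C_3r}$-solution $\phi$ on $Q_{10r}(z)$ with $|\phi(z)|\ge e^{-Ar}$ is $(\varepsilon,e^{-C_3r})$-full on some $(b,g)$-block contained in $Q_{2r}(z)$. The exact version also holds.
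\end{theorem}

\begin{proof}
Take $\theta,k,b$ from Lemma \ref{lem:tips} with $\zeta=\varepsilon c_0/(4d)$, and put $g=\lfloor\varepsilon b/(2d)\rfloor$. Define
\[
\tau_0=e^{-C_2r},\qquad \tau_j=\tau_{j-1}^2e^{-C_1r}\quad(1\le j\le d),
\]
and define $C_3$ by $\tau_d=e^{-C_3r}$. With $z$ as the center, apply Theorem \ref{thm:uc}, and for each $j$ apply Lemma \ref{lem:tips} with $(v,\tau,\eta)=(v_j,\tau_{j-1},\tau_j)$. The total probability of failure is at most $e^{-r^{1/5}}+de^{-r}$. Suppose that all these conclusions hold, and let $\phi$ be as in the statement. Then
\[
S=\{x\in Q_r(z):|\phi(x)|\ge\tau_0\}
\]
has at least $c_0r^d$ elements.

For $x\in S$ and $t\in\{0,\dots,b-1\}^d$, define a path in $Q_{3r/2}(z)$ by
\[
x^{(0)}=x,\qquad x^{(j)}=x^{(j-1)}+e_1+t_jv_j .
\]
The site $x^{(j-1)}$ lies on the segment with direction $v_j$, length $b$ and tip $x^{(j)}$. Call $(x,t)$ \emph{bad} if $|\phi(x^{(d)})|<\tau_d$. For a bad pair there is $j$ such that
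\[
|\phi(x^{(j-1)})|\ge\tau_{j-1}\qquad\text{and}\qquad|\phi(x^{(j)})|<\tau_j .
\]

Fix $j$. The pair $(x,t)$ is determined by $y=x^{(j)}$ and $t$. If $y$ is not exceptional, there are fewer than $k$ possible values of $t_j$. So the number of possibilities for $(y,t_j)$ is at most $\zeta r^db+k|Q_{3r/2}|\le2\zeta r^db$. Summing over $j$ and the other coordinates of $t$, we find at most
\[
2d\zeta r^db^d\le\tfrac12\varepsilon|S|b^d
\]
bad pairs. Hence some $x\in S$ belongs to at most $\varepsilon b^d/2$ of them.

Write $x=p+\sum_j\alpha_jv_j$, with $p$ as in the definition of a block and integers $0\le\alpha_j<g$. The block $B$ associated with $p$ has $b^d$ sites and lies in $Q_{2r}(z)$. All but at most $dgb^{d-1}\le\varepsilon b^d/2$ of its sites are endpoints of paths from $x$. Thus $|\phi|<\tau_d$ on at most $\varepsilon b^d$ sites of $B$.

In the exact case, $S$ is the support of $\phi$ in $Q_r(z)$, a pair is bad if $\phi(x^{(d)})=0$, and the count is unchanged.
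\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

The three theorems follow from one bound on the dimension of a space of approximate eigenvectors.

\begin{proposition}\label{prop:dim}
Let $A,\Gamma\ge1$. There are $C_4,C,c>0$ such that the following holds for large $r$ and all $k\ge1$. Let $\Lambda$ be a cube. Let $Z$ be a set contained in a cube of radius $\Gamma r$, with $Q_{10r}(z)\subset\Lambda$ for all $z\in Z$.
\begin{enumerate}
\item[(a)] With probability at most $Ce^{-ck}+e^{-r^{1/6}}$, there is a $k$-dimensional subspace $\cK\subset\ell^2(\Lambda)$ all of whose unit vectors satisfy
\[
\|(H_\Lambda-E)\phi\|\le e^{-C_4r}\qquad\text{and}\qquad\max_{z\in Z}|\phi(z)|\ge e^{-Ar}.
\]
\item[(b)] With probability at most $C|\Lambda|e^{-ck}+e^{-r^{1/6}}$, some eigenspace of $H_\Lambda$ has a $k$-dimensional subspace $\cK$ in which no nonzero vector vanishes on all of $Z$.
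\end{enumerate}
The constants do not depend on $\Lambda$, $Z$ or $E$.
\end{proposition}

\begin{proof}
We start with (a). Apply Theorem \ref{thm:full} with $\varepsilon=(1-q)/2$, and put $\tau=e^{-C_3r}$ and $C_4=2C_3+1$. Then $\eta=e^{-C_4r}$ satisfies $2\eta\le\kappa\tau^2$ for large $r$. Below, ``full'' means $(\varepsilon,\tau)$-full.

Let $\mathcal B$ be the family of blocks contained in $Q_{2r}(z)$ for some $z\in Z$. Then $|\mathcal B|\le M$ for a constant $M$. Let $\mathcal U$ be the event that the conclusion of Theorem \ref{thm:full} holds at every $z\in Z$, so that $\PP(\mathcal U^c)\le e^{-r^{1/6}}$. Put $m=\lfloor(k-1)/M\rfloor$. By enlarging $C$, we may assume that $m\ge1$.

Suppose that $\mathcal U$ holds and that $\cK$ exists. Then every unit vector of $\cK$ is full on some member of $\mathcal B$. We claim that there are $B\in\mathcal B$ and a subspace $\cK'\subset\cK$ with the following property:
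\begin{equation}\label{eq:robust}
\begin{gathered}
\text{every subspace of $\cK'$ of codimension at most $m$}\\
\text{contains a unit vector that is full on $B$.}
\end{gathered}
\end{equation}
If not, go through the blocks in turn. For each one, pass to a subspace of codimension at most $m$ in the current space that contains no unit vector full on that block. Since $k>Mm$, the final subspace is nonzero. Its unit vectors are full on no member of $\mathcal B$, which is a contradiction.

Let $\mathcal G_B$ be the event that there are $\cK$ as in (a) and $\cK'\subset\cK$ satisfying \eqref{eq:robust}. On $\mathcal G_B$ we choose sites $z_1,\dots,z_m\in B$ one at a time. Given $z_1,\dots,z_{j-1}$, property \eqref{eq:robust} provides a unit vector $\phi_j\in\cK'$ that vanishes at these sites and is full on $B$. There are then at least $(1-\varepsilon)|B|$ choices of $z_j$ with $|\phi_j(z_j)|\ge\tau$.

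So on $\mathcal G_B$, the event of Lemma \ref{lem:tri}(a) holds for at least $(1-\varepsilon)^m|B|^m$ of the tuples in $B^m$. By that lemma, the expected number of such tuples is at most $q^m|B|^m$. Markov's inequality gives
\begin{equation}\label{eq:avg}
\PP(\mathcal G_B)\le\Big(\frac{q}{1-\varepsilon}\Big)^m=\Big(\frac{2q}{1+q}\Big)^m .
\end{equation}
Summing over $B\in\mathcal B$ and adding $\PP(\mathcal U^c)$ proves (a).

For (b), use the exact version of Theorem \ref{thm:full}. After $z_1,\dots,z_m$ have been chosen, \eqref{eq:robust} also provides a nonzero vector $\phi_{m+1}\in\cK'$ that vanishes at all of them. Lemma \ref{lem:tri}(b) then gives \eqref{eq:avg} with an extra factor $|\Lambda|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $A=\Gamma=1$ in Proposition \ref{prop:dim}, and let $r$ be large. Let $I=(E-e^{-C_4r},E+e^{-C_4r})$. Let $\Lambda=Q_L$, and let $P$ be the spectral projection of $H_\Lambda$ onto $I$.

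Consider a cube $Z=Q_r(z)$ with $Q_{11r}(z)\subset\Lambda$. The matrix $P\mathbf 1_ZP$ has rank at most $|Z|$ and eigenvalues in $[0,1]$. Let $\cK$ be the span of its eigenvectors with eigenvalue at least $1/|Z|$. Then
\[
\tr(\mathbf 1_ZP)\le\dim\cK+1,\qquad \dim\cK\le|Z| .
\]
A unit vector $\phi\in\cK$ lies in the range of $P$, so $\|(H_\Lambda-E)\phi\|\le e^{-C_4r}$. It also satisfies $\sum_{x\in Z}\phi(x)^2\ge1/|Z|$, so $\max_Z|\phi|\ge1/|Z|\ge e^{-r}$. Proposition \ref{prop:dim}(a) gives
\[
\EE\tr(\mathbf 1_ZP)\le1+\sum_{k=1}^{|Z|}\big(Ce^{-ck}+e^{-r^{1/6}}\big)\le C .
\]

All but $CrL^{d-1}$ sites of $\Lambda$ can be covered by disjoint cubes of this kind, and each remaining site contributes at most $1$ to $\tr P$. Hence
\[
\frac{1}{|\Lambda|}\,\EE\tr P\le Cr^{-d}+\frac{Cr}{L}.
\]
Since $I$ is open, letting $L\to\infty$ gives $\nu(I)\le Cr^{-d}$.

For small $\varepsilon$, take $r=\lfloor\log(1/(2\varepsilon))/C_4\rfloor$, so that $[E,E+\varepsilon]\subset I$. The remaining values of $\varepsilon$ are covered by enlarging $C$.
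\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:box} and \ref{thm:mult}]
We may assume that $L$ is large. Put $\Lambda=Q_L$, $r=\lfloor4^{-d}L/20\rfloor$ and $Z=Q_{L-10r}$. We must show that an approximate eigenvector cannot be negligible on all of $Z$. As in \cite[Section 3]{LZ}, we move away from the faces of $\Lambda$ one coordinate at a time.

Let $\phi\in\ell^2(\Lambda)$ be a unit vector with
\[
\|(H_\Lambda-E)\phi\|\le\tfrac12(2D)^{-L}|\Lambda|^{-1/2}.
\]
Start from a site where $|\phi|\ge|\Lambda|^{-1/2}$. For $i=1,\dots,d$ in turn, apply Lemma \ref{lem:cone} $n_i=\lfloor4^{-i}L\rfloor$ times. Use the direction $-e_i$ if the $i$-th coordinate is nonnegative at the start of this stage, and the direction $e_i$ otherwise.

There are fewer than $L$ steps in total, so $|\phi|\ge(2D)^{-L}|\Lambda|^{-1/2}$ at every site visited. In particular these sites lie in $\Lambda$. The sites at which the equation is used also lie in $\Lambda$, because $2n_i\le L/2$.

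Stage $i$ changes the $i$-th coordinate by between $n_i$ and $2n_i$, so afterwards $|x_i|\le L-n_i$. The later stages change this coordinate by at most $\sum_{j>i}n_j\le4^{-i}L/3$. The final site therefore satisfies
\[
|x_i|\le L-\tfrac23\,4^{-i}L+1\le L-10r\qquad\text{for all }i,
\]
and so it lies in $Z$. Thus $\max_Z|\phi|\ge(2D)^{-L}|\Lambda|^{-1/2}\ge e^{-Ar}$ for a constant $A$.

If the constant $C$ in Theorem \ref{thm:box} is large enough, this applies to every unit vector in the spectral subspace of $[E-e^{-CL},E+e^{-CL}]$, and also $e^{-CL}\le e^{-C_4r}$. Theorem \ref{thm:box} now follows from Proposition \ref{prop:dim}(a).

The same path, built from the second assertion of Lemma \ref{lem:cone}, shows that no eigenvector of $H_\Lambda$ vanishes on all of $Z$. Theorem \ref{thm:mult} follows from Proposition \ref{prop:dim}(b).
\end{proof}

\begin{remark}
Identical distributions were used only to define $\nu$. Assumption \ref{ass} is preserved, with a larger $K$, when a bounded deterministic potential is added to $V$. Theorems \ref{thm:box} and \ref{thm:mult} therefore hold for Bernoulli noise on an arbitrary bounded background. In that setting, the proof of Theorem \ref{thm:main} gives the same modulus of continuity for every weak limit point of the expected empirical spectral measures.
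\end{remark}

\end{document}
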